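\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dZ}{\mathbb{Z}}
\newcommand{\ddb}{i\partial\bar\partial}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Limits of Ricci Flat Manifolds]{Limits of Ricci Flat Manifolds and the\\ Instability of Bounded Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how much of a two sided Ricci bound survives in a measured Gromov-Hausdorff limit. In the first part of the paper the dimension is free to grow. We prove that every compact K\"ahler manifold with positive Ricci curvature is a limit of compact Ricci flat manifolds. In particular the round two-sphere, complex projective space and every convex surface are limits of Calabi-Yau manifolds. We also determine the closure of the class $|\Ric|\leq\kappa$ for $\kappa>0$: it equals the closure of the class $\Ric+\nabla^2f\geq-\kappa g$. Hence Naber's path space notion of bounded Ricci curvature is not stable, and any dimension free notion which is stable admits every smooth space satisfying only the lower bound.

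In the second part we fix the dimension. We build limits of closed five-manifolds, with bounded diameter and arbitrarily small Ricci curvature, whose manifold points have arbitrarily small measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

The purpose of this paper is to decide whether bounded Ricci curvature can have a weak theory as robust as the one for lower Ricci curvature. The condition $CD(-\kappa,\infty)$ of Lott-Villani \cite{LV} and Sturm \cite{St06} has three features. On a smooth metric measure space $(M,g,e^{-f}dv_g)$ it is equivalent to
\begin{align}\label{e:lower}
\Ric+\nabla^2f\geq-\kappa g\, ,
\end{align}
it makes no reference to the dimension, and it passes to measured Gromov-Hausdorff limits.

Naber \cite{Na13} discovered that the two sided bound
\begin{align}\label{e:bounded}
-\kappa g\leq\Ric+\nabla^2f\leq\kappa g
\end{align}
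is equivalent to dimension free estimates on path space. He used them to define the class $BR(\kappa,\infty)$ of metric measure spaces with bounded Ricci curvature, which has the first two features. Haslhofer-Naber \cite{HN} developed the parabolic version, and Sturm \cite{St21} proposed upper bounds based on optimal transport. The third feature has been the difficulty. Sturm's stable version requires a uniform extendability of geodesics, and his entropic bound without this requirement is not stable \cite{Li}.

For noncollapsed sequences the upper bound has very strong consequences in the limit \cite{CN}. Under collapse it has long been known that the limit may gain curvature. This occurs for quotients \cite{Lo}, for the K3 surfaces of Gross-Wilson \cite{GW}, and in general for Calabi-Yau fibrations, where the limit has Ricci curvature equal to a Weil-Petersson form \cite{To}. In these examples the gain is of a special type, and obeys equations of its own. One could therefore hope for a weaker form of \eqref{e:bounded} which allows for it, is stable, and still says more than \eqref{e:lower}.

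We will see that there is no such condition without a bound on the dimension. Even the exact equation $\Ric=0$, on closed K\"ahler manifolds, can converge to an arbitrary K\"ahler metric with $\Ric>0$. These results form the first part of the paper and are introduced in Section \ref{s:intro_I}. In the second part we show that a bound on the dimension does not give the limit a manifold structure almost everywhere. See Section \ref{s:intro_II}.

\section{Introduction to Part I: Limits in Unbounded Dimension}\label{s:intro_I}

\subsection{Preliminaries}

By a {\it space} we mean a compact metric space with a Borel probability measure of full support. Closed manifolds are connected and carry their normalized volume. Weighted manifolds $(M,g,e^{-f}dv_g)$ are smooth and normalized to have mass one. All limits of spaces are taken in the measured Gromov-Hausdorff topology. This topology is metrizable, so a limit of limits is a limit. We write $|\Ric|$ for the operator norm, and we identify a K\"ahler form with its metric. A {\it Calabi-Yau manifold} is a projective manifold with trivial canonical bundle, equipped with a Ricci flat K\"ahler metric.

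\subsection{Limits of Ricci Flat Manifolds}

Our first main result is the following.

\begin{theorem}\label{t:CY}
Let $(B,\omega)$ be a compact K\"ahler manifold with $\Ric(\omega)>0$. Then there are Calabi-Yau manifolds $(X_j,\omega_j)$ such that
\begin{align}
(X_j,\omega_j)\to(B,\omega)\, .
\end{align}
\end{theorem}

Conversely, by the stability of $CD(0,\infty)$, a closed Riemannian manifold which is a limit of Ricci flat manifolds has $\Ric\geq0$. So among K\"ahler manifolds only the borderline case is left undecided. The dimensions of our $X_j$ tend to infinity.

\begin{corollary}\label{c:sphere}
The following hold:
\begin{enumerate}
\item The round $S^2$ and the Fubini-Study $\dC\dP^n$ are limits of Calabi-Yau manifolds. So is the boundary of any convex body in $\dR^3$, with its intrinsic distance and area measure.
\item For no $\kappa\geq0$ is the class $BR(\kappa,\infty)$ closed under limits. Indeed, it does not contain all smooth limits of closed Ricci flat manifolds.
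\end{enumerate}
\end{corollary}
\begin{proof}
An oriented surface is K\"ahler, and every convex surface is a limit of smooth convex surfaces of positive curvature. This gives (1). By \cite{Na13} a smooth space is $BR(\kappa,\infty)$ if and only if \eqref{e:bounded} holds. For (2) apply (1) to a small round sphere.
\end{proof}

Let us describe the construction. We choose a section $s$ of $K_B^{-m}$, with $m$ large, whose zero divisor $D$ is equidistributed with respect to $\Ric(\omega)$. The equation
\begin{align}\label{e:fermat}
s\,z_0^m+z_1^m+\cdots+z_{m-1}^m=0
\end{align}
defines a smooth manifold $X\to B$ with trivial canonical bundle. When its fibers are shrunk, the Ricci flat metrics of $X$ converge to a metric on $B$ which is Ricci flat off $D$, and whose volume form is that of a cone of angle $2\pi(1-\frac1m)$ along $D$. As $m\to\infty$ these small and evenly spread defects add up to the tensor $\Ric(\omega)$. The large dimension of the fiber is what allows each defect to be so small.

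The ingredients have precedents. Collapsing along a Calabi-Yau fibration was analyzed by Tosatti \cite{To} and Tosatti-Weinkove-Yang \cite{TWY}. The equidistribution of random divisors is due to Shiffman-Zelditch \cite{SZ}. Cone singularities along pluri-anticanonical divisors as a substitute for a smooth twisting form go back to Donaldson \cite{Do}. To our knowledge it was not known that any of the spaces named in Corollary \ref{c:sphere}.1 with a smooth metric is a limit of closed Ricci flat manifolds.

\subsection{Characterizing Limits with Bounded Ricci Curvature}

If we ask for a two sided bound rather than an equation, then we can drop the K\"ahler hypothesis and give a complete answer.

\begin{theorem}\label{t:closure}
Let $\kappa\geq0$ and let $Z$ be a space. Then the following are equivalent:
\begin{enumerate}
\item[(L1)] $Z$ is a limit of closed manifolds $M_j$ with $|\Ric_j|\leq\kappa_j$, where $\kappa_j\to\kappa$.
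\item[(L2)] $Z$ is a limit of closed weighted manifolds with $\Ric_j+\nabla^2f_j\geq-\kappa_jg_j$, where $\kappa_j\to\kappa$.
\end{enumerate}
If $Z$ is itself a closed weighted manifold, then these are also equivalent to
\begin{enumerate}
\item[(L3)] $\Ric+\nabla^2f\geq-\kappa g$.
\end{enumerate}
When $\kappa>0$ one may take $\kappa_j=\kappa$ in {\rm(L1)}.
\end{theorem}

\begin{corollary}\label{c:nogo}
Let $\kappa>0$, and let $\mathcal{C}$ be a class of spaces which is closed under limits and contains every closed manifold with $|\Ric|\leq\kappa$. Then $\mathcal{C}$ contains every closed weighted manifold satisfying \eqref{e:lower}, and every limit of these.
\end{corollary}

Thus the three features listed in Section \ref{s:intro} are incompatible for two sided bounds. Moreover, every compact example known for lower Ricci curvature is also an example for bounded Ricci curvature. This applies for instance to the compact spaces of Hupp-Naber-Wang \cite{HNW}, in which no open set is a manifold.

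The proof uses warped products with tori, which Lott \cite{Lo} used to realize the weight $f$. The new point is that a Nash embedding, repeated over many circles, will absorb an arbitrary positive tensor.

\section{Introduction to Part II: Limits in Fixed Dimension}\label{s:intro_II}

Naber asked in \cite[Section 3]{Na20} whether a collapsed limit with a lower Ricci bound contains an open set of full measure which is a topological manifold. The answer is no, by \cite{HNW} and by Zhou \cite{Zh}. Those constructions give no upper bound on the Ricci curvature. We will see that the answer is still no under a two sided bound in a fixed dimension. Let us call a point a {\it manifold point} if some neighborhood of it is homeomorphic to a manifold, with or without boundary.

\begin{theorem}\label{t:five}
For each $\epsilon>0$ there are closed five-manifolds $M_j$ with
\begin{align}
|\Ric_j|\leq\epsilon\, ,\qquad\diam\,M_j\leq2\, ,
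\end{align}
which converge to a space $Z$ whose set of manifold points has measure less than $\epsilon$.
\end{theorem}

We use Anderson's surgery with the Schwarzschild metric \cite{An92}. As in his Dehn fillings \cite{An06}, we perform it along long primitive circles of a flat torus. The torus can then collapse while the surgeries remain visible in the limit.

\begin{remark}
In our example the manifold points are dense, and we do not know whether this must be so in a fixed dimension. We also do not know whether Theorem \ref{t:CY} holds for non-K\"ahler $B$, or whether the dimension must tend to infinity in Theorems \ref{t:CY} and \ref{t:closure}.
\end{remark}

\part{The Case of Unbounded Dimension}

The outline of this part is as follows. In Section \ref{s:criterion} we prove a convergence criterion, which will be applied three times. In Section \ref{s:CY} we build the manifolds \eqref{e:fermat}, and in Section \ref{s:finish} we finish the proof of Theorem \ref{t:CY}. Section \ref{s:closure} is independent of these and proves Theorem \ref{t:closure}.

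\section{Convergence of K\"ahler Fibrations}\label{s:criterion}

Throughout this Section $(B,\omega)$ is a compact K\"ahler manifold of complex dimension $n$, and $V=\int_B\omega^n$. Let $D\subseteq B$ be a divisor, possibly empty, and put $B^\circ=B\setminus D$.

We call a closed positive current $\eta=\omega+\ddb\varphi$ {\it admissible} if $\varphi$ is bounded and $\eta$ is a smooth K\"ahler metric on $B^\circ$. By \cite{BT}, if $\eta'\in[\omega]$ is a K\"ahler metric then $\eta^n$ and $\eta'\wedge\eta^{n-1}$ are positive measures of mass $V$ which do not charge $D$. We write $d_\eta$ for the length distance of $(B^\circ,\eta)$, and $Z(\eta)$ for its completion with the measure $V^{-1}\eta^n$.

\begin{proposition}\label{p:criterion}
Let $(Y,\omega_Y)$ be a compact K\"ahler manifold of complex dimension $N$. Let $\pi:Y\to B$ be a surjective holomorphic map with connected fibers which is a submersion on $Y^\circ=\pi^{-1}(B^\circ)$. Let $\eta$ be admissible, and let $\omega_j$ be K\"ahler metrics on $Y$ with $\Ric(\omega_j)\geq0$ and normalized volumes $\nu_j$. Assume the following:
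\begin{enumerate}[(a)]
\item $[\omega_j]=[\pi^*\omega+t_j\omega_Y]$ with $0\leq t_j\to0$.
\item $\nu_j\to\nu$ in total variation, where $\nu(Y^\circ)=1$, $\nu$ has a smooth positive density on $Y^\circ$, and $\pi_*\nu=V^{-1}\eta^n$.
\item $\omega_j\to\pi^*\eta$ in $L^1_{loc}(Y^\circ)$.
\end{enumerate}
Then $Z(\eta)$ is compact and $(Y,\omega_j)\to Z(\eta)$.
\end{proposition}

\begin{remark}
For Calabi-Yau fibrations the Gromov-Hausdorff convergence is known from \cite{GTZ,STZ}. For $Y=B$ there are related statements in \cite{CDS}, and see also the discussion in \cite{GSS}. We include a short proof which covers all the cases we need.
\end{remark}

\begin{proof}
Let $d_j$ be the distance of $\omega_j$, and put $d_\infty(x,y)=d_\eta(\pi x,\pi y)$ on $Y^\circ\times Y^\circ$. We will show that $d_j\to d_\infty$ in $\nu\otimes\nu$-measure.

{\bf Step 1: The upper bound.} Fix $x,y\in Y^\circ$ and $\epsilon>0$. Over $B^\circ$ the map $\pi$ is a fiber bundle with connected fibers. So there is a smooth curve $c:[0,1]\to Y^\circ$ from $x$ to $y$ whose projection has $\eta$-length less than $d_\infty(x,y)+\epsilon$. Choose a smooth family $e_\tau$ of embeddings of a Euclidean ball into $Y^\circ$ with $e_\tau(0)=c(\tau)$. For $(x',y')$ in a small neighborhood $U$ of $(x,y)$ put
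\begin{align}
c_{x',y'}(\tau)=e_\tau\big((1-\tau)e_0^{-1}(x')+\tau e_1^{-1}(y')\big)\, .
\end{align}
These curves join $x'$ to $y'$. If $U$ is small their projections have length less than $d_\infty(x',y')+2\epsilon$.

The map $(x',y')\mapsto c_{x',y'}(\tau)$ pushes $\nu\otimes\nu|_U$ forward to a measure whose density is bounded uniformly in $\tau$. By (c) and Fubini's theorem, the $\omega_j$-length of $c_{x',y'}$ therefore converges in $L^1(U)$ to the $\eta$-length of its projection. Countably many such $U$ cover $Y^\circ\times Y^\circ$, and $\epsilon$ was arbitrary. Hence
\begin{align}\label{e:upper}
(d_j-d_\infty)_+\to0\quad\text{in measure}\, .
\end{align}

{\bf Step 2: The diameter.} Let $\delta=\frac129^{-N}$. By \eqref{e:upper} and (b) there is an $R$ such that, for large $j$, some $d_j$-ball $B_R(x_j)$ has $\nu_j$-measure at least $1-\delta$. Suppose $d_j(x_j,y)=\rho>2R$. Then $B_{\rho-R}(y)$ is disjoint from $B_R(x_j)$, while the Bishop-Gromov inequality gives
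\begin{align}
\nu_j\big(B_{\rho-R}(y)\big)\geq\Big(\frac{\rho-R}{\rho+R}\Big)^{2N}\nu_j\big(B_{\rho+R}(y)\big)\geq9^{-N}(1-\delta)>\delta\, .
\end{align}
This is impossible, so $\diam(Y,d_j)\leq4R$.

{\bf Step 3: The differential of $\pi$.} On $Y^\circ$ let $\lambda_1\leq\cdots\leq\lambda_n$ be the nonzero eigenvalues of $\pi^*\eta$ with respect to $\omega_j$. Thus $\lambda_n^{1/2}$ is the operator norm of $d\pi$, and $\lambda_1^{-1/2}$ is the largest length of a horizontal lift of an $\eta$-unit vector. The horizontal lift is the shortest lift. Comparing it with the lift to a fixed complement of the fibers, we get from (c) that $(1-\lambda_1)_+\to0$ in measure. This function is bounded, so by (b) its $\nu_j$-integral tends to zero.

On the other hand, $\pi^*\eta$ is a closed positive current on $Y$ in the class $[\pi^*\omega]$. Using (a) and $(\pi^*\omega)^{n+1}=0$ we find
\begin{align}
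\int_{Y^\circ}\sum_a\lambda_a\,d\nu_j\leq N\,\frac{\int_Y\pi^*\omega\wedge\omega_j^{N-1}}{\int_Y\omega_j^N}\longrightarrow N\binom{N-1}{n-1}\binom{N}{n}^{-1}=n\, .
\end{align}
Combining the two estimates gives $\int(\lambda_n-1)_+\,d\nu_j\to0$.

{\bf Step 4: The lower bound.} The analytic set $Y\setminus Y^\circ$ has real codimension at least two. So for each $j$ and almost every $(x,y)$ there is a unique minimizing $\omega_j$-geodesic $\gamma_{xy}$, and it lies in $Y^\circ$. Projecting it to $B^\circ$ gives
\begin{align}
d_\infty(x,y)\leq d_j(x,y)+\int_{\gamma_{xy}}(\lambda_n-1)_+\,ds\, .
\end{align}
The segment inequality of Cheeger-Colding \cite[Theorem 2.11]{CC}, with Steps 2 and 3, now yields
\begin{align}
\iint(d_\infty-d_j)_+\,d\nu_j\,d\nu_j\leq C(N)R\int(\lambda_n-1)_+\,d\nu_j\to0\, .
\end{align}
Together with \eqref{e:upper} this shows that $d_j\to d_\infty$ in measure.

{\bf Step 5: Identifying the limit.} By Step 2 and the Bishop-Gromov inequality, the spaces $(Y,\omega_j)$ are uniformly bounded and uniformly doubling. So every subsequence has a further subsequence converging to some space $Z'$. Sample $k$ independent points of $(Y,\nu_j)$ and form their matrix of distances. By (b) and Step 4, its law converges to the corresponding law for $Z(\eta)$. Thus $Z'$ and $Z(\eta)$ have the same distance matrix distributions for every $k$. Both are complete and separable, and both measures have full support. By Gromov's reconstruction theorem \cite[$3\frac12.5$]{Gr} they are isomorphic.
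\end{proof}

When there are no fibers, hypothesis (c) is automatic.

\begin{corollary}\label{c:criterion}
Let $\eta$ be admissible, and let $\eta_j\in[\omega]$ be K\"ahler metrics on $B$ with $\Ric(\eta_j)\geq0$. If $\eta_j^n\to\eta^n$ in total variation, then $(B,\eta_j)\to Z(\eta)$.
\end{corollary}
\begin{proof}
Let $A_j\geq G_j$ be the arithmetic and geometric means of the eigenvalues of $\eta_j$ with respect to $\eta$ on $B^\circ$. By hypothesis $G_j^n\to1$ in $L^1(\eta^n)$, and hence $G_j\to1$ in $L^1(\eta^n)$. Also
\begin{align}
\int A_j\,\eta^n=\int\eta_j\wedge\eta^{n-1}=V\, .
\end{align}
So the nonnegative functions $A_j-G_j$ tend to zero in $L^1(\eta^n)$. By the equality case of the inequality between the two means, all eigenvalues tend to $1$ in measure. They are dominated by $nA_j$, which converges in $L^1(\eta^n)$, so they tend to $1$ in $L^1(\eta^n)$. We may now apply Proposition \ref{p:criterion} with $Y=B$, $\pi=\mathrm{id}$ and $t_j=0$.
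\end{proof}

\section{Calabi-Yau Manifolds over a Fano Manifold}\label{s:CY}

In this Section we assume that $\Ric(\omega)>0$. The volume form $\omega^n$ induces a Hermitian metric on $K_B^{-1}$ with curvature $\Ric(\omega)$. In particular $K_B^{-1}$ is ample and $B$ is projective. We write $|s|$ for the induced norm of a section of $K_B^{-m}$.

\subsection{Choosing the Divisor}

\begin{lemma}\label{l:sections}
For all large $m$ there are sections $s_m\in H^0(B,K_B^{-m})$, transverse to the zero section, such that
\begin{align}\label{e:sections}
|s_m|^{-2/m}\to1\quad\text{in }L^2(B,\omega^n)\, .
\end{align}
\end{lemma}
\begin{proof}
Let $\{\sigma_a\}$ be an orthonormal basis of $H^0(B,K_B^{-m})$ for the $L^2$ product with volume form $\Ric(\omega)^n$, and put $\rho_m=\sum|\sigma_a|^2$. By \cite{Ti,Ze}, $m^{-n}\rho_m$ converges uniformly to a positive constant. In particular $\rho_m>0$ for large $m$, and $\rho_m^{1/m}\to1$ uniformly.

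Let $s=\sum\xi_a\sigma_a$, where the $\xi_a$ are independent standard complex Gaussians. At each point, $|s|^2/\rho_m$ is exponentially distributed with mean one. Hence for $p=1,2$ we have
\begin{align}
\dE\,|s|^{-2p/m}=\rho_m^{-p/m}\,\Gamma\Big(1-\frac pm\Big)\to1
\end{align}
uniformly on $B$. It follows that $\dE\int_B\big(|s|^{-2/m}-1\big)^2\omega^n\to0$. Since $\rho_m>0$ the linear system has no base points, so by Bertini's theorem $s$ is almost surely transverse to the zero section. We let $s_m$ be a transverse section for which the last integral is at most its expectation.
\end{proof}

For the rest of this Section we fix a large $m\geq4$, and write $s=s_m$ and $D=\{s=0\}$. We define
\begin{align}\label{e:F}
F_m=c_m|s|^{-2/m}\, ,
\end{align}
where $c_m$ is chosen so that $\int F_m\,\omega^n=V$. By \eqref{e:sections} we have $F_m\to1$ in $L^2$ as $m\to\infty$.

\subsection{The Total Space}

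Let $\dP$ be the bundle of lines in $K_B\oplus\mathcal{O}_B^{m-1}$. A point of $\dP$ over $b\in B$ is written $[z_0:\cdots:z_{m-1}]$, with $z_0\in K_{B,b}$ and $z_1,\ldots,z_{m-1}\in\dC$. Then $s(b)z_0^m$ is a complex number, so \eqref{e:fermat} defines a hypersurface $X\subseteq\dP$. Let $\pi:X\to B$ be the projection.

\begin{lemma}\label{l:CY}
The following hold:
\begin{enumerate}
\item $X$ is a smooth projective manifold of complex dimension $N=n+m-2$. The map $\pi$ is surjective with connected fibers, and is a submersion over $B^\circ$.
\item $X$ carries a nowhere vanishing holomorphic $N$-form $\Omega$.
\item If $\nu$ is the probability measure proportional to $|\Omega\wedge\bar\Omega|$, then $\pi_*\nu=V^{-1}F_m\,\omega^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose local coordinates $w$ on $B$ and trivialize $K_B$ by $dw=dw^1\wedge\cdots\wedge dw^n$. Then $s$ is represented by a holomorphic function $\hat s(w)$, and $X$ is the zero set of
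\begin{align}
P(w,z)=\hat s(w)z_0^m+z_1^m+\cdots+z_{m-1}^m\, .
\end{align}
At a critical point of $P$ with $z\neq0$ we would have $z_1=\cdots=z_{m-1}=0$. Then $z_0\neq0$, and so $\hat s(w)=0$ and $d\hat s(w)=0$. This contradicts transversality, so $X$ is smooth. The fibers are hypersurfaces in $\dC\dP^{m-1}$ and hence are connected. Where $\hat s\neq0$ the $z$-derivative of $P$ is already nonzero, so $\pi$ is a submersion there. This proves (1).

For (2), let $\sigma=\sum_a(-1)^az_a\,dz_0\wedge\cdots\wedge\widehat{dz_a}\wedge\cdots\wedge dz_{m-1}$ and consider
\begin{align}\label{e:form}
\frac{dw\wedge\sigma}{P}\, .
\end{align}
Both $\sigma$ and $P$ are homogeneous of degree $m$ in $z$, so this is locally a meromorphic top form on $\dP$. A change of coordinates multiplies $dw$ by a Jacobian $J(w)$ and $z_0$ by $J(w)^{-1}$, and it leaves $P$ unchanged. The terms involving $dJ$ vanish against $dw$, so $dw\wedge\sigma$ is unchanged as well. Thus \eqref{e:form} is globally defined. It has no zeros and has a simple pole along $X$. Its Poincar\'e residue is the required form $\Omega$.

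For (3), work over a coordinate ball $U\subseteq B^\circ$ and choose a root $\hat s^{1/m}$. The substitution $y_0=\hat s^{1/m}z_0$ identifies $\pi^{-1}(U)$ with $U\times Q$, where $Q\subseteq\dC\dP^{m-1}$ is the Fermat hypersurface of degree $m$. In these terms
\begin{align}
\Omega=\pm\,\hat s^{-1/m}\,dw\wedge\Omega_Q\, ,
\end{align}
where $\Omega_Q$ is the standard residue form of $Q$. So $\pi_*\nu$ equals $|\hat s|^{-2/m}|dw\wedge d\bar w|$ up to a constant which does not depend on $U$. Since $|s|^2=|\hat s|^2\det(g_{a\bar b})^m$ up to a normalizing constant, this measure is a constant multiple of $|s|^{-2/m}\omega^n$. Neither measure charges $D$, and both sides of (3) have mass one.
\end{proof}

\subsection{Collapsing the Fibers}

Fix a K\"ahler metric $\omega_X$ on $X$. By Yau's theorem \cite{Ya}, for each $t>0$ there is a unique Ricci flat K\"ahler metric
\begin{align}
\omega_{t}\in[\pi^*\omega+t\omega_X]\, .
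\end{align}
Its normalized volume is $\nu$ for every $t$. We use the following result, which we state for a smooth base.

\begin{theorem}[\cite{To}, {\cite[Theorem 1.3]{TWY}}]\label{t:TWY}
Let $X$ be a compact K\"ahler manifold with trivial canonical bundle. Let $\pi:X\to B$ be a surjective holomorphic map with connected fibers onto a compact K\"ahler manifold $(B,\omega)$ with $0<\dim B<\dim X$, which is a submersion over $B^\circ$. Let $\omega_t$ and $\nu$ be as above. Then there is a positive current $\eta=\omega+\ddb\varphi$, with $\varphi$ bounded, which is a smooth K\"ahler metric on $B^\circ$ and satisfies $V^{-1}\eta^n=\pi_*\nu$. As $t\to0$ we have $\omega_t\to\pi^*\eta$ uniformly on compact subsets of $\pi^{-1}(B^\circ)$.
\end{theorem}

Let $\eta_m$ be this current for the manifold of Lemma \ref{l:CY}. It is admissible, and $\eta_m^n=F_m\omega^n$. All hypotheses of Proposition \ref{p:criterion} hold, and so
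\begin{align}\label{e:first_limit}
(X,\omega_t)\to Z(\eta_m)\quad\text{as }t\to0\, .
\end{align}

\section{Finishing the Proof of Theorem \ref{t:CY}}\label{s:finish}

It remains to show that $Z(\eta_m)\to(B,\omega)$. The constants in the proof of Proposition \ref{p:criterion} depend on the dimension, so we cannot let $m\to\infty$ on the manifolds $X$ themselves. Instead we approximate $Z(\eta_m)$ a second time, by smooth metrics on $B$. The regularization is the one used for cone metrics in \cite{CDS}.

\begin{lemma}\label{l:smoothing}
For $\epsilon>0$ let $\eta_{m,\epsilon}\in[\omega]$ be the K\"ahler metric, given by Yau's theorem, with
\begin{align}
\eta_{m,\epsilon}^n=c_{m,\epsilon}\big(|s_m|^2+\epsilon\big)^{-1/m}\omega^n\, ,
\end{align}
where $c_{m,\epsilon}$ normalizes the total volume. Then $\Ric(\eta_{m,\epsilon})\geq0$. As $\epsilon\to0$ we have $\eta_{m,\epsilon}^n\to F_m\omega^n$ in total variation and $(B,\eta_{m,\epsilon})\to Z(\eta_m)$.
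\end{lemma}
\begin{proof}
On $B^\circ$ we have $\ddb\log|s_m|^2=-m\,\Ric(\omega)$. The function $x\mapsto\log(e^x+\epsilon)$ is convex, and therefore
\begin{align}
\Ric(\eta_{m,\epsilon})&=\Ric(\omega)+\frac1m\ddb\log\big(|s_m|^2+\epsilon\big)\notag\\
&\geq\Big(1-\frac{|s_m|^2}{|s_m|^2+\epsilon}\Big)\Ric(\omega)\geq0\, .
\end{align}
By continuity this holds on all of $B$. The volume forms converge by the monotone convergence theorem. The last claim is then Corollary \ref{c:criterion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:CY}]
Fix a distance which metrizes the convergence of spaces. For each large $m$, use \eqref{e:first_limit} to choose a Calabi-Yau manifold $(X_m,\omega_{t_m})$ within distance $\frac1m$ of $Z(\eta_m)$. Use Lemma \ref{l:smoothing} to choose $\epsilon_m$ such that $(B,\eta_{m,\epsilon_m})$ is within distance $\frac1m$ of $Z(\eta_m)$, and such that $\eta_{m,\epsilon_m}^n$ is within $\frac1m$ of $F_m\omega^n$ in total variation.

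Since $F_m\to1$ in $L^2$, we get $\eta_{m,\epsilon_m}^n\to\omega^n$ in total variation. These metrics all live on $B$, lie in $[\omega]$, and have nonnegative Ricci curvature. Corollary \ref{c:criterion}, with $D=\emptyset$ and $\eta=\omega$, gives $(B,\eta_{m,\epsilon_m})\to(B,\omega)$. By the triangle inequality $(X_m,\omega_{t_m})\to(B,\omega)$.
\end{proof}

\section{Bounded Ricci Curvature and the Proof of Theorem \ref{t:closure}}\label{s:closure}

Let $(B,g)$ be a closed Riemannian manifold, and let $u_1,\ldots,u_q$ be smooth functions on it. For $\delta>0$ consider the metric
\begin{align}\label{e:warped}
g_\delta=g+\delta^2\sum_{\alpha=1}^qe^{2u_\alpha}d\theta_\alpha^2
\end{align}
on $B\times T^q$, and put $f=-\sum u_\alpha$. The projection to $B$ is a Riemannian submersion. It pushes the volume forward to a multiple of $e^{-f}dv_g$, and its fibers have diameter $O(\delta)$. So as $\delta\to0$ the manifolds \eqref{e:warped} converge to $(B,g,e^{-f}dv_g)$, with the measure normalized.

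Let $e_\alpha$ be the unit vector along the $\alpha$-th circle, and let $\Delta_f=\Delta-\langle\nabla f,\nabla\cdot\rangle$. The standard formulas for a multiply warped product give
\begin{align}\label{e:warped_ricci}
&\Ric(g_\delta)\big|_{TB}=\Ric(g)+\nabla^2f-\sum_\alpha du_\alpha\otimes du_\alpha\, ,\notag\\
&\Ric(g_\delta)(e_\alpha,e_\alpha)=-\Delta_fu_\alpha\, ,
\end{align}
and all other components vanish. The first line depends quadratically on the $u_\alpha$, while each eigenvalue in the second line depends linearly on just one of them. We exploit this by splitting each function into many small copies.

\begin{proposition}\label{p:absorb}
Let $(B,g,e^{-f}dv_g)$ be a closed weighted manifold with $\Ric+\nabla^2f>-\kappa g$, where $\kappa\geq0$. For each $\epsilon>0$ there is a $q$ such that $B$ is a limit of metrics on $B\times T^q$ with $|\Ric|\leq\kappa+\epsilon$.
\end{proposition}
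\begin{proof}
The tensor $\Ric+\nabla^2f+\kappa g$ is a smooth Riemannian metric on $B$. By Nash's embedding theorem \cite{Nash} there are smooth functions $\phi_1,\ldots,\phi_k$ with
\begin{align}
\sum_{a=1}^kd\phi_a\otimes d\phi_a=\Ric+\nabla^2f+\kappa g\, .
\end{align}
Let $\ell$ be a large integer and let $q=2k\ell$. For our $q$ functions $u_\alpha$ we take $\ell$ copies of each of
\begin{align}
u_a^\pm=-\frac fq\pm\frac{\phi_a}{\sqrt{2\ell}}\, ,\qquad a=1,\ldots,k\, .
\end{align}
Then $\sum u_\alpha=-f$, and the cross terms cancel in pairs to give
\begin{align}
\sum_\alpha du_\alpha\otimes du_\alpha=\frac1q\,df\otimes df+\sum_ad\phi_a\otimes d\phi_a\, .
\end{align}
By \eqref{e:warped_ricci} the Ricci tensor of $g_\delta$ equals $-\kappa g-\frac1q\,df\otimes df$ on $TB$. Its remaining eigenvalues are
\begin{align}
\frac{\Delta_ff}{q}\mp\frac{\Delta_f\phi_a}{\sqrt{2\ell}}\, .
\end{align}
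Thus $|\Ric(g_\delta)|\leq\kappa+C\ell^{-1/2}$, where $C$ depends on neither $\ell$ nor $\delta$. Fix $\ell$ large and let $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:closure}]
That (L1) implies (L2) is clear. For the converse, apply Proposition \ref{p:absorb} to the $j$-th weighted manifold, with the constant $|\kappa_j|+\frac1j$ and with $\epsilon=\frac1j$, and pass to a diagonal sequence. If $\kappa>0$, rescaling the resulting metrics by factors which tend to one arranges that $|\Ric_j|\leq\kappa$.

Now let $Z$ be a closed weighted manifold. Then (L3) implies (L2) by taking a constant sequence. Conversely, the condition $CD(K,\infty)$ is stable under limits, and on a weighted manifold it is equivalent to $\Ric+\nabla^2f\geq Kg$ \cite{LV,St06}. So (L2) implies (L3).
\end{proof}

\part{The Case of Fixed Dimension}

In this part we prove Theorem \ref{t:five}. Section \ref{s:surgery} describes a single surgery on a flat five-torus. In Section \ref{s:five} we perform infinitely many of them and study the limit.

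\section{Surgery along a Primitive Circle}\label{s:surgery}

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[\frac34,\infty)$. Given a radius $s$ and a mass $0<\mu<s/8$, put
\begin{align}
W(r)=1-\frac{2\mu}{r}\chi\Big(\frac rs\Big)\, ,\qquad h_{s,\mu}=W^{-1}dr^2+r^2g_{S^2}\, ,\qquad 2\mu<r\leq s\, .
\end{align}
Note that $0<W\leq1$, and that $W=1$ near $r=s$. We call the completion of $h_{s,\mu}$ a {\it modified ball}. It is homeomorphic to the shell $\{2\mu\leq r\leq s\}$, its metric dominates the Euclidean one, and its diameter is at most $Cs$ for a universal constant $C$.

Consider the five dimensional metric
\begin{align}\label{e:surgery}
h_{s,\mu}+W\,d\tau^2+dz^2\, .
\end{align}
Its Ricci eigenvalues are $0$ in the $z$ direction, and
\begin{align}
-\frac{(rW)''}{2r}=\frac{\mu\,\chi''(r/s)}{s^2r}\, ,\qquad\frac{1-(rW)'}{r^2}=\frac{2\mu\,\chi'(r/s)}{s\,r^2}
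\end{align}
on the $(r,\tau)$ plane and on $S^2$ respectively. These vanish for $r\leq s/2$. Hence
\begin{align}\label{e:surgery_ricci}
|\Ric|\leq C\mu s^{-3}\, .
\end{align}
Near $r=2\mu$ the metric \eqref{e:surgery} is the product of a line with the Riemannian Schwarzschild metric. It closes up smoothly there when $\tau$ has period $8\pi\mu$.

Now let $T^2_\delta=\dR^2/\delta\dZ^2$, and suppose that $\theta=\delta(a,1)$, with $a\in\dZ$, has length $8\pi\mu$. Let $(\tau,z)$ be orthonormal linear coordinates on $\dR^2$ with $\partial_\tau$ parallel to $\theta$. The vectors $\theta$ and $\delta(1,0)$ generate the lattice. Dividing \eqref{e:surgery} by $\theta$ and completing gives a smooth manifold. On it $\delta(1,0)$ acts by a rotation in $\tau$ composed with a nontrivial translation in $z$, so the action is free and discrete. The quotient is a smooth compact manifold with boundary. Near its boundary it agrees with the flat product $\bar B_s(0^3)\times T^2_\delta$, and so it can be glued in place of that product.

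The torus $T^2_\delta$ still acts by isometries, and since $W\leq1$ its orbits have diameter at most $2\delta$. The orbit space is the modified ball. The factors of $W$ cancel in the volume form of \eqref{e:surgery}, so the volume pushes forward to $\delta^2$ times Lebesgue measure on the shell.

\section{Proof of Theorem \ref{t:five}}\label{s:five}

\subsection{The Limit Space}

Let $T^3=\dR^3/\dZ^3$ and let $\beta>0$ be small. Choose pairwise disjoint closed balls $\bar B_i=\bar B_{s_i}(p_i)\subseteq T^3$, with $s_i\leq\beta2^{-i}$, whose union is dense. This can be done inductively: let $p_i$ be the first point of a fixed countable dense set which is not yet covered, and take $s_i$ small enough. Put $\mu_i=\beta s_i^3$, and define
\begin{align}
Z_j=T^3\setminus\bigcup_{i\leq j}B_{2\mu_i}(p_i)\, ,\qquad Z=\bigcap_jZ_j\, ,
\end{align}
each with normalized Lebesgue measure. Let $d_j$ be the length distance on $Z_j$ given by $h_{s_i,\mu_i}$ on $\bar B_i$ for $i\leq j$, and by the flat metric elsewhere.

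Given a curve in $Z_j$ with endpoints in $Z_{j+1}$, we may replace the part between its first and last point in $\bar B_{j+1}$ by a curve in the modified ball of length at most $Cs_{j+1}$. So on $Z_{j+1}$ we have
\begin{align}
d_j\leq d_{j+1}\leq d_j+Cs_{j+1}\, .
\end{align}
Therefore $d_j$ converges uniformly on $Z$ to a distance $d$. This distance is continuous for the topology of $T^3$ and dominates the flat distance. Since $Z$ is compact, $d$ induces the subspace topology. The set $Z$ is $C\beta2^{-j}$-dense in $Z_j$, and the measures converge in total variation. The measure on $Z$ has full support because the shells are dense in $Z$. Hence $Z_j\to Z$. For $\beta$ small all these spaces have diameter less than $\frac32$.

\subsection{The Approximating Manifolds}

Fix $j$ and let $\delta$ be small. For $i\leq j$ choose $a_i\in\dZ$ such that
\begin{align}
\mu_i'=\frac{\delta\sqrt{a_i^2+1}}{8\pi}
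\end{align}
lies in $[\mu_i-\delta,\mu_i]$. Starting from the flat torus $T^3\times T^2_\delta$, perform the surgery of Section \ref{s:surgery} over each $\bar B_i$ with $i\leq j$, using the mass $\mu_i'$ and the vector $\delta(a_i,1)$. This gives a closed five-manifold $M_{j,\delta}$. By \eqref{e:surgery_ricci} it satisfies $|\Ric|\leq C\beta$, which is at most $\epsilon$ for $\beta$ small.

The orbit space of $M_{j,\delta}$ is the space $Z_j$ built with the masses $\mu_i'$, and it depends continuously on these masses. As $\delta\to0$ the orbits shrink and $\mu_i'\to\mu_i$, so $M_{j,\delta}\to Z_j$. A diagonal sequence $M_j$ converges to $Z$ and has $\diam\,M_j\leq2$.

\subsection{The Manifold Points}

Let $K=T^3\setminus\bigcup\bar B_i$. For $\beta$ small, $Z\setminus K$ has measure less than $\epsilon$. It is therefore enough to show that no $x\in K$ is a manifold point.

Let $S_i=\partial B_{2\mu_i}(p_i)$. This sphere has a neighborhood in $Z$ which is homeomorphic to $S^2\times[0,1)$. The union of the balls is dense, their radii tend to zero, and $x$ lies in none of them. So every neighborhood of $x$ contains $\bar B_i\cap Z$ for infinitely many $i$.

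Suppose a connected open neighborhood $U$ of $x$ were a manifold, with or without boundary. It contains a shell, so it has dimension three. By invariance of domain, each $S_i\subseteq U$ is an open and closed subset of the manifold boundary $\partial U$. These spheres accumulate at $x$, so $x\in\partial U$. Since $\partial U$ is locally connected, $x$ has a connected neighborhood in $\partial U$. This neighborhood meets one of the $S_i$, and hence is contained in it. But $x\notin S_i$, a contradiction. This finishes the proof of Theorem \ref{t:five}. \qed

\begin{thebibliography}{TWY18}

\bibitem[An92]{An92} M. Anderson, {\it Hausdorff perturbations of Ricci-flat manifolds and the splitting theorem}, Duke Math. J. 68 (1992).

\bibitem[An06]{An06} M. Anderson, {\it Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006).

\bibitem[BT82]{BT} E. Bedford and B. A. Taylor, {\it A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).

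\bibitem[CC96]{CC} J. Cheeger and T. Colding, {\it Lower bounds on Ricci curvature and the almost rigidity of warped products}, Ann. of Math. 144 (1996).

\bibitem[CN15]{CN} J. Cheeger and A. Naber, {\it Regularity of Einstein manifolds and the codimension 4 conjecture}, Ann. of Math. 182 (2015).

\bibitem[CDS15]{CDS} X. Chen, S. Donaldson and S. Sun, {\it K\"ahler-Einstein metrics on Fano manifolds. I: Approximation of metrics with cone singularities}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Do12]{Do} S. Donaldson, {\it K\"ahler metrics with cone singularities along a divisor}, in Essays in Mathematics and its Applications, Springer, 2012.

\bibitem[Gr99]{Gr} M. Gromov, {\it Metric Structures for Riemannian and Non-Riemannian Spaces}, Birkh\"auser, 1999.

\bibitem[GTZ20]{GTZ} M. Gross, V. Tosatti and Y. Zhang, {\it Geometry of twisted K\"ahler-Einstein metrics and collapsing}, Comm. Math. Phys. 380 (2020).

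\bibitem[GW00]{GW} M. Gross and P. M. H. Wilson, {\it Large complex structure limits of K3 surfaces}, J. Differential Geom. 55 (2000).

\bibitem[GSS26]{GSS} B. Guo, J. Song and J. Sturm, {\it Ricci entropy, RCD structures and K\"ahler spaces}, arXiv:2609.28986.

\bibitem[HN18]{HN} R. Haslhofer and A. Naber, {\it Characterizations of the Ricci flow}, J. Eur. Math. Soc. 20 (2018).

\bibitem[HNW23]{HNW} E. Hupp, A. Naber and K.-H. Wang, {\it Lower Ricci curvature and nonexistence of manifold structure}, arXiv:2308.03909.

\bibitem[Li26]{Li} Z. Li, {\it Entropic Ricci bounds at conic singularities and boundaries}, arXiv:2611.15796.

\bibitem[Lo03]{Lo} J. Lott, {\it Some geometric properties of the Bakry-\'Emery-Ricci tensor}, Comment. Math. Helv. 78 (2003).

\bibitem[LV09]{LV} J. Lott and C. Villani, {\it Ricci curvature for metric-measure spaces via optimal transport}, Ann. of Math. 169 (2009).

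\bibitem[Na13]{Na13} A. Naber, {\it Characterizations of bounded Ricci curvature on smooth and nonsmooth spaces}, arXiv:1306.6512.

\bibitem[Na20]{Na20} A. Naber, {\it Conjectures and open questions on the structure and regularity of spaces with lower Ricci curvature bounds}, SIGMA 16 (2020), 104.

\bibitem[Ns56]{Nash} J. Nash, {\it The imbedding problem for Riemannian manifolds}, Ann. of Math. 63 (1956).

\bibitem[SZ99]{SZ} B. Shiffman and S. Zelditch, {\it Distribution of zeros of random and quantum chaotic sections of positive line bundles}, Comm. Math. Phys. 200 (1999).

\bibitem[STZ19]{STZ} J. Song, G. Tian and Z. Zhang, {\it Collapsing behavior of Ricci-flat K\"ahler metrics and long time solutions of the K\"ahler-Ricci flow}, arXiv:1904.08345.

\bibitem[St06]{St06} K.-T. Sturm, {\it On the geometry of metric measure spaces. I}, Acta Math. 196 (2006).

\bibitem[St17]{St21} K.-T. Sturm, {\it Remarks about synthetic upper Ricci bounds for metric measure spaces}, arXiv:1711.01707.

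\bibitem[Ti90]{Ti} G. Tian, {\it On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. 32 (1990).

\bibitem[To10]{To} V. Tosatti, {\it Adiabatic limits of Ricci-flat K\"ahler metrics}, J. Differential Geom. 84 (2010).

\bibitem[TWY18]{TWY} V. Tosatti, B. Weinkove and X. Yang, {\it The K\"ahler-Ricci flow, Ricci-flat metrics and collapsing limits}, Amer. J. Math. 140 (2018).

\bibitem[Ya78]{Ya} S.-T. Yau, {\it On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation. I}, Comm. Pure Appl. Math. 31 (1978).

\bibitem[Ze98]{Ze} S. Zelditch, {\it Szeg\H{o} kernels and a theorem of Tian}, Internat. Math. Res. Notices (1998).

\bibitem[Zh24]{Zh} S. Zhou, {\it Examples of Ricci limit spaces with infinite holes}, preprint, 2024.

\end{thebibliography}

\end{document}
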